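# Irreversible Coagulation Is Dynamically Universal

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a uniform way to turn any continuous vector field on a cube into a kernel for Smoluchowski's coagulation equation whose rescaled solutions simulate that field. The kernel is a rational function, homogeneous of degree zero, and bounded between two positive constants. There is no source, sink, or fragmentation, and the mass is finite. We prove that the simulation has any prescribed accuracy, uniformly in time, and that it survives small changes in the kernel and the initial data. We also obtain a single kernel for which the normalized number of clusters can follow every slowly varying signal, up to a small change of speed. Thus neither self-similarity nor any periodic or almost periodic weakening of it describes finite-mass coagulation in general.

## 1 Introduction

Smoluchowski's equation [18] describes clusters that grow by merging in pairs. It is a basic model for aerosols, colloids, and polymers [1, 11]. For homogeneous kernels, its long-time theory is organized around the *scaling hypothesis* [8, 20], which says that a solution of finite mass, once rescaled, approaches a fixed profile. The hypothesis is a theorem for the solvable kernels under suitable moment conditions [12], and for small bounded perturbations of the constant kernel [5]. Self-similar solutions exist for many other kernels [6, 7]. Leyvraz [11] lists a general proof among the old problems of the subject.

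Other behavior is known in degenerate or driven settings. The diagonal kernel, which merges only clusters of equal size, has solutions that become periodic after rescaling [10]. There is formal and numerical evidence of instability for nearby kernels of degree one [9]. Menon and Pego [14] found chaos for the solvable kernels, but it is supplied by heavy tails in the initial data, and for the constant kernel it needs infinite mass. Oscillations have been observed numerically with injection or shattering [2, 4], and even in that setting [4] names the discovery of chaos as a major challenge.

Our aim is to determine how complicated the rescaled dynamics can be with finite mass, a strictly positive bounded kernel, and no driving. We show that it can approximate any finite-dimensional dynamics. Comparable universality theorems are known for parabolic equations [17] and potential wells [19].

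Our construction has two parts. The first keeps the coarse size distribution close to the exponential profile of the constant kernel for all time. The second stores information in the *phase* $\omega\log x \bmod 2\pi$ of a cluster of size $x$, where $\omega$ is large. The kernel favors mergers whose product has a suitable phase, while leaving the average merger rate almost unchanged. The phases then behave as the species of a bimolecular reaction network that we can program.

No exact tuning is needed, since the simulation works on open sets of kernels and of initial data.

Section 2 recalls the equation, and Section 3 defines robust simulation. Section 4 treats the coarse size distribution. Section 5 contains the construction and the main theorem. Section 6 builds one kernel for all signals, and Section 7 concludes. The technical proofs are in the appendices.

## 2 Coagulation Equations

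A *kernel* is a continuous symmetric function $K$ on $(0,\infty)^2$ that is bounded between two positive constants. It is *homogeneous* (of degree zero) if it depends only on $x/y$. It is *rational* if
$$K(x,y)=\Pi\big(xy/(x+y)^2\big)$$
for a polynomial $\Pi$ with rational coefficients. The coagulation equation is
$$\partial_t f(x)=\frac12\int_0^xK(y,x-y)f(y)f(x-y)\,dy-f(x)\int_0^\infty K(x,y)f(y)\,dy .$$

A *datum* is a nonzero, nonnegative element of $X=L^1((1+x)\,dx)\cap L^2(dx)$. By Young's inequality, the right-hand side is given by a bounded bilinear map on $X$. Picard iteration and the usual a priori bounds therefore give a unique global nonnegative solution, which depends continuously on the datum and conserves the mass $\int xf$.

We write
$$N=\int f,\qquad g=\frac fN,\qquad E=\iint K(x,y)g(x)g(y)\,dx\,dy,\qquad \tau=\log\frac{N(0)}{N(t)} .$$
Since $dN/dt=-EN^2/2$, we have $\tau=\log t+O(1)$ as $t\to\infty$, and
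$$\frac{tN}{2}=\int_0^\tau \frac{e^{\sigma-\tau}}{E(\sigma)}\,d\sigma. \tag{2.1}$$
From now on a prime denotes $d/d\tau$. The probability density $g$ has mean $s=s_0e^\tau$ and satisfies
$$\Big(\int\phi g\Big)'=\int\phi g+\frac1E\iint K(x,y)\,[\phi(x+y)-\phi(x)-\phi(y)]\,g(x)g(y)\,dx\,dy. \tag{2.2}$$
We abbreviate $g(x)g(y)\,dx\,dy$ to $gg$, and we put $\hat g(\xi)=\int e^{-i\xi x}g(x)\,dx$.

## 3 Simulation and Robustness

An *observable* is a functional $\iint O(x/y)\,gg$, where $O$ is bounded, real, and continuous. Observables do not change when $f$ is dilated or multiplied by a constant, so they depend only on the shape of the distribution.

Let $Q=[-1,1]^d$, with the maximum norm. Let $F:Q\to\mathbb R^d$ be continuous, and let $\epsilon>0$. A simulation of $F$ uses

- observables $Z=(Z_1,\dots,Z_d)$,
- a continuous family of data $(f^z)_{z\in Q}$, and
- positive constants $\mu$ (the speed), $\rho$ (the output amplitude), and $\gamma$ (the tolerance).

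For a given solution, let $\tau^*\in[0,\infty]$ be the first time at which $Z$ is not in the interior of $Q$.

A kernel $K_*$ *robustly $\epsilon$-simulates* $F$ if these objects can be chosen so that the following hold for every kernel $K$ with $\sup|K-K_*|\le\gamma$, every $z\in Q$, and every datum within distance $\gamma$ of $f^z$ in $X$.

- **(R1)** $|Z(0)-z|\le\epsilon$.
- **(R2)** $|\mu^{-1}Z'(\tau)-F(Z(\tau))|\le\epsilon$ for all $\tau<\tau^*$.
- **(R3)** $|tN/2-1-\rho Z_1(\tau)|\le\epsilon\rho+2e^{-\tau}$ for all $\tau<\tau^*$.

Suppose that $z_jF_j(z)<-\epsilon$ whenever $|z_j|=1$. Then (R2) forces $\tau^*=\infty$ for every solution that starts in the interior. If $F$ is also Lipschitz, Gronwall's inequality shows that $Z$ follows an orbit of $F$ to within $O_T(\epsilon)$ on every time window of length $T/\mu$, however late. Condition (R3) says that the first coordinate can be read by counting clusters.

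## 4 Size Stabilization

Our kernels are far from the constant $1$ in the supremum norm, but close to it in a weaker sense. For a bounded function $H$ on $(0,\infty)^2$ and $A>0$, define
$$[H]_A=\sup\Big|\iint H(x,y)\,a(x)\,b(y)\,dx\,dy\Big| .$$
The supremum is over all $s>0$ and all complex functions $a,b$ that both satisfy
$$\int|a|\le1,\qquad \int x|a|\le s,\qquad s^{1/2}\|a\|_2\le A .$$
We have $[H]_A\le\sup|H|$. Multiplying $H$ by a unimodular function of $x$ alone, or of $y$ alone, does not change $[H]_A$.

**Lemma 4.1 (Oscillation Lemma).** *If $H$ is a bounded smooth function of $x/y$, then for every $A$,*
$$[(x+y)^{i\nu}H]_A\to0\qquad\text{as }|\nu|\to\infty .$$

To apply this lemma at all times, we need an $L^2$ bound that does not deteriorate. The next theorem provides one.

**Theorem 4.2 (Size Stabilization Theorem).** *For all $\Lambda\ge2$, $R\ge1$, and $\eta_0>0$ there are $A,\delta>0$ with the following property. Assume that*

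1. *$\Lambda^{-1}\le K\le\Lambda$, $\ [K-1]_A\le\delta$, and $|K-1|\le\delta$ whenever $x/y\notin[1/R,R]$;*
2. *$s_0^{1/2}\|g_0\|_2\le\Lambda$, and $|\hat g_0(\xi)-(1+i\xi s_0)^{-1}|\le\delta\min(1,|\xi|s_0)$ for all $\xi$.*

*Then for all $\tau\ge0$ and $a>0$,*
$$s^{1/2}\|g_\tau\|_2\le A,\qquad \Big|\int_0^{as}g_\tau-(1-e^{-a})\Big|\le\eta_0 .$$

Both results are proved in Appendix A.

## 5 Robust Simulation of Vector Fields

We first specify how one phase passes from two parents to their product. Below, $\alpha$ and $\beta$ stand for the differences between the phase of the product and the phases of its parents.

**Construction 5.1.** Let $n$ be a power of two, and let $M=20(2n+1)^2$. Put
$$\Phi(\theta)=\sum_{m\in\mathbb Z}\Phi_me^{im\theta},\qquad \Phi_0=1,\qquad \Phi_m=\Big(1-\frac1M\Big)\Big(1-\frac{|m|}M\Big)_+\quad(m\ne0),$$
$$V(u)=\frac1{\Phi_1}\Big(\cos u-\frac4M\cos\big((2n+1)u\big)\Big),$$
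and define
$$\Psi(\alpha,\beta)=\frac{1+V(\frac{\alpha-\beta}2)}2\,\Phi\Big(\frac{\alpha+\beta}2\Big)+\frac{1-V(\frac{\alpha-\beta}2)}2\,\Phi\Big(\frac{\alpha+\beta}2+\pi\Big).$$

**Observation 5.2.** *The function $\Psi$ is symmetric, and $\Psi\ge1/M$. It is the trigonometric polynomial $\sum_{a,b\in\mathbb Z}\Psi_{ab}e^{i(a\alpha+b\beta)}$ with*
$$\Psi_{ab}=\begin{cases}\Phi_{a+b}&\text{if }a=b,\\ \Phi_{a+b}/(2\Phi_1)&\text{if }|a-b|=1,\\ -2\Phi_{a+b}/(M\Phi_1)&\text{if }|a-b|=2n+1,\\ 0&\text{otherwise.}\end{cases}\tag{5.1}$$

*Proof.* Separating the even and odd harmonics of $\Phi$ gives (5.1). Since $\Phi-1/M$ is a positive multiple of a Fejér kernel, it remains to show that $|V|\le1$.

Because $V(u+\pi)=-V(u)$, we may assume $|u|\le\pi/2$. If $|u|\le1/(2n+1)$, then
$$0\le\Phi_1V(u)\le1-(4/M)\cos1\le1-2/M.$$
Otherwise $0\le\cos u\le1-20/(3M)$, and again $|\Phi_1V(u)|\le1-2/M$. Finally, $1-2/M\le(1-1/M)^2=\Phi_1$. ∎

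The identity $\Psi_{10}=\Psi_{01}=1/2$ means that the first Fourier mode of the phase distribution is inherited without linear loss, so it can serve as a memory. The high harmonic in $V$ makes this compatible with strict positivity. That harmonic disturbs the memory by an amount exponentially small in $n$, whereas the room $1/M$ that it creates is only polynomially small. The program fits between these two scales.

For $k\in\mathbb Z^d$ we write $|k|_1=\sum|k_j|$. The unit vectors are $e_1,\dots,e_d$, and $\mathbb N$ includes $0$.

**Construction 5.3.** Let $F$ and $\epsilon$ be given. By the Weierstrass theorem, choose real polynomials
$$G_j(I)=\sum_{k\in\mathbb N^d,\ |k|_1\le D}G_{jk}I^k$$
such that, with $I_j=(2+z_j)/16$,
$$|32\,I_jG_j(I)-F_j(z)|\le\epsilon/2\qquad(z\in Q,\ 1\le j\le d).\tag{5.2}$$
The remaining parameters are $n$, $R$, $\rho$, and $\omega$, to be chosen in that order.

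1. *Phase rule.* Let $\mu=n^{-2d-1}$. For $\alpha,\beta\in\mathbb R^d$, define
$$P(\alpha,\beta)=\prod_{j=1}^d\Psi(\alpha_j,\beta_j)+\mu\sum_{j,k}G_{jk}\Big[\cos\big((k+e_j)\cdot\alpha-k\cdot\beta\big)+\cos\big((k+e_j)\cdot\beta-k\cdot\alpha\big)\Big].$$
We take $n>D$ so large that $P\ge M^{-d}/2$.

2. *Observables.* Fix $\lambda\in\mathbb R^d$ with rationally independent entries. Let $Z_j$ be the observable given by
$$O_j(x/y)=16\cos\big(\omega\lambda_j\log(x/y)\big)-2.$$

3. *Kernel.* Let $\chi:(0,\infty)\to[0,1]$ be smooth, with $\chi(u)=\chi(1/u)$, equal to $1$ on $[R^{-1/2},R^{1/2}]$ and to $0$ outside $[1/R,R]$. Define
$$K_*(x,y)=1+\chi\Big(\frac xy\Big)\Big[P\Big(\omega\lambda\log\frac{x+y}x,\ \omega\lambda\log\frac{x+y}y\Big)-1-\rho\,O_1\Big(\frac xy\Big)\Big].$$

4. *Data.* For $z\in Q$, let $r_j=\sqrt{2+z_j}/4$ and
$$f^z(x)=e^{-x}\prod_{j=1}^d\frac{1-r_j^2}{1-2r_j\cos(\omega\lambda_j\log x)+r_j^2}.$$

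For small $\rho$, the function $K_*$ is a smooth homogeneous kernel. The data are smooth on $(0,\infty)$, and $0<f^z\le3^de^{-x}$. We can now state the main theorem.

**Theorem 5.4.** *For every continuous $F:Q\to\mathbb R^d$ and every $\epsilon>0$, the parameters of Construction 5.3 can be chosen so that $K_*$ robustly $\epsilon$-simulates $F$. Some rational kernel does so as well, with the same observables and data.*

The proof rests on two lemmas. Write
$$P=\sum_{a,b\in\mathbb Z^d}P_{ab}\,e^{i(a\cdot\alpha+b\cdot\beta)},\qquad \nu_k=\omega\,k\cdot\lambda,\qquad c_k=\int x^{-i\nu_k}g .$$
Then $c_0=1$, $c_{-k}=\overline{c_k}$, and $|c_k|\le1$. Along a solution we put $I_j=|c_{e_j}|^2$, so that $Z_j=16I_j-2$. By (5.1),
$$P_{00}=1,\qquad P_{a,-a}=0\quad(a\ne0).\tag{5.3}$$

The first lemma says that the modes $c_k$ obey a quadratic system up to an error that stays small forever.

**Lemma 5.5 (Reduction Lemma).** *Given $n$ and $\eta>0$, there are $R$, $\rho\in(0,\eta)$, $\omega$, and $\gamma$ such that the following hold for all kernels and data allowed in Section 3.*

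- **(a)** *$|c_k(0)-r^k|\le\eta$ for $k\in\mathbb N^d$ with $|k|_1\le n$.*
- **(b)** *$\big|c_k'+c_k-\sum_{a+b=k}P_{ab}c_ac_b\big|\le\eta$ for $0<|k|_1\le n$ and all $\tau\ge0$.*
- **(c)** *$|E-1+\rho Z_1|\le\eta\rho$ for all $\tau\ge0$.*
- **(d)** *$s^{1/2}\|g_\tau\|_2$ is bounded in $\tau$.*

In this system the higher modes are continually restored to products of the basic modes $c_{e_j}$. The basic modes therefore run the program.

**Lemma 5.6 (Restoration Lemma).** *There is a constant $C$, depending only on $d$ and the $G_j$, with the following property. For every large power of two $n$ there is $\eta\in(0,2^{-n}]$ such that (a) and (b) imply*
$$|Z_j'-32\mu I_jG_j(I)|\le C\mu/n^2\qquad(\tau<\tau^*,\ 1\le j\le d).$$

These lemmas are proved in Appendices B and C.

*Proof of Theorem 5.4.* Take $n$ large, then $\eta$ from Lemma 5.6, and then $R,\rho,\omega,\gamma$ from Lemma 5.5. The implied constants below do not depend on $n$.

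By (a), $|Z(0)-z|\le32\eta$, which gives (R1). Lemma 5.6 and (5.2) give (R2) once $C/n^2\le\epsilon/2$.

For $\sigma\le\tau<\tau^*$, conditions (c) and (R2) give
$$\frac1{E(\sigma)}=1+\rho Z_1(\tau)+O\big(\rho\eta+\rho\mu(\tau-\sigma)\big).$$
Substituting into (2.1), we obtain
$$\frac{tN}2=(1-e^{-\tau})\big(1+\rho Z_1(\tau)\big)+O\big(\rho(\eta+\mu)\big).$$
This gives (R3) for large $n$.

Finally, $K_*$ is symmetric, homogeneous, and equal to $1$ at extreme size ratios. It is therefore a continuous function of $xy/(x+y)^2\in[0,1/4]$. By the Weierstrass theorem, some rational kernel lies within $\gamma/2$ of it. That kernel simulates $F$ with tolerance $\gamma/2$. ∎

## 6 One Kernel for All Signals

Condition (R2) allows a small error at every instant. We now show that such errors do not prevent us from prescribing the entire future of the cluster count.

**Theorem 6.1.** *For every $\epsilon\in(0,1)$ there are a rational kernel, constants $\mu,\rho>0$, and a continuous curve of smooth data bounded by $81e^{-x}$ with the following property. For every $1$-Lipschitz function $\zeta:\mathbb R\to[-1,1]$, there are a datum on the curve and a $C^1$ function $h$ with $|h'-\mu|\le\epsilon\mu$ such that*
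$$\limsup_{t\to\infty}\Big|\frac{tN(t)}2-1-\rho\,\zeta(h(\tau))\Big|\le\epsilon\rho .$$

*Proof.* We iterate a map with two registers, alternately computing into one and copying back to the other. This device is due to Branicky [3]; Klinge, Lathrop, and Lutz [15] use a robust chemical form of it.

Let $w=\epsilon/20$ and $\Theta(v)=\frac12\sin(2\pi v/w)$. Choose $B$ with $4e^{-2B}\le w/2$. Take $d=4$ and write $z=(v,u,p\cos\varphi,p\sin\varphi)$. For $1/4\le p\le3/4$, define $F$ by
$$\dot v=B(-\sin\varphi)_+(u-v),\qquad \dot u=B(\sin\varphi)_+(\Theta(v)-u),\qquad \dot p=\tfrac12-p,\qquad\dot\varphi=1,$$
and extend it continuously to $Q$.

Consider an exact orbit that starts with $\varphi=0$, $|p-\frac12|\le0.1$, and $|u|,|v|\le0.6$. During the first half turn, $v$ is fixed and the distance from $u$ to $\Theta(v)$ shrinks by the factor $e^{-2B}$. During the second, $u$ is fixed and $v$ moves monotonically toward $u$, with the same contraction.

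Apply Theorem 5.4 with accuracy $\epsilon_0\le w$. It gives a rational kernel with speed $\mu_0$ and amplitude $\rho_0$. Use the data $f^{(b,0,1/2,0)}$ for $b\in J_0=[-\frac12,\frac12]$.

The field $F$ is Lipschitz in the region above. If $\epsilon_0$ is small enough, Gronwall's inequality applied one turn at a time therefore shows the following. The curve $Z$ stays in the interior of $Q$ forever, and $|\varphi'-\mu_0|\le\epsilon\mu_0$. Let $v_0(b)$ be the initial value of $v$, and for $i\ge1$ let $v_i(b)$ be its value when $\varphi=2\pi i$. Then
$$|v_0-b|\le w,\qquad |v_{i+1}-\Theta(v_i)|\le w.$$
Between these samples, $v$ stays within $2w$ of the segment joining $v_i$ to $v_{i+1}$. The starting bounds on $p,u,v$ hold again after each turn, so one choice of $\epsilon_0$ serves for all turns. Each $v_i$ is continuous in $b$, because $\varphi'>0$.

Put $a_i=\zeta(iw)/4$. Suppose that $J_i$ is a compact interval with $v_i(J_i)\supseteq[-0.4,0.4]$, as is true for $i=0$. By the intermediate value theorem, it has a compact subinterval $J_{i+1}$ with
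$$v_i(J_{i+1})=[a_i,a_i+w].$$
The map $\Theta$ sends this last interval onto $[-\frac12,\frac12]$, so $v_{i+1}(J_{i+1})\supseteq[-0.4,0.4]$, and the induction continues.

Choose $b\in\bigcap_iJ_i$, and let $h=w\varphi/(2\pi)$. When $2\pi i\le\varphi\le2\pi(i+1)$, both $a_i$ and $a_{i+1}$ are within $w/4$ of $\zeta(h)/4$. Hence $|v-\zeta(h)/4|\le4w$, and (R3) gives
$$\Big|\frac{tN}2-1-\frac{\rho_0}4\zeta(h)\Big|\le5w\rho_0+2e^{-\tau}.$$
The theorem follows with $\rho=\rho_0/4$ and $\mu=w\mu_0/(2\pi)$. ∎

**Corollary 6.2.** *Some rational kernel has a solution with exponentially decaying datum for which $tN(t)$ is not asymptotically almost periodic in $\log t$. For this solution there is no function $\tilde s(t)>0$ such that $\tilde s^{\,2}f(t,\tilde s\,\cdot)$ converges vaguely on $(0,\infty)$ to a nonzero measure.*

*Proof.* Take $\epsilon=1/4$, and let $\zeta$ equal each of $1$ and $-1$ on arbitrarily long intervals of $[0,\infty)$. Then $tN/2-1$ exceeds $\rho/2$ on arbitrarily long intervals of $\log t$, and lies below $-\rho/2$ on others. This proves the first claim.

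Suppose that $\tilde s$ exists. The probability densities $\tilde g=s\,g(s\,\cdot)$ have mean $1$, and they are bounded in $L^2$ by Lemma 5.5(d). By (2.2), their second moment $m_2$ satisfies $m_2'\le-m_2+2\sup K/\inf K$, so it is bounded. They therefore form a tight family on $(0,\infty)$ whose limit points have mean $1$.

The assumed limit is nonzero, so $\tilde s/s$ is eventually bounded above and away from zero. All limit points of $\tilde g$ are thus dilations of one another. Having the same mean, they coincide. It follows that $E$ converges, and by (2.1) so does $tN$. This contradicts the first claim. ∎

## 7 Conclusion

Homogeneity, positivity, boundedness, and analyticity of the kernel, even combined with exponential decay of the data, do not make coagulation asymptotically simple. Every finite-dimensional vector field can be simulated by the shape of the size distribution, and one kernel can produce every slowly varying output.

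The results have three limits. The kernels are designed for the purpose and have degree zero, so we make no claim about physical kernels such as the Brownian one. The simulation is approximate in the sense of (R2), and we do not assert a conjugacy of flows. Finally, although the observables $Z_j$ vary by amounts of order one, the amplitude $\rho$ seen in the cluster count is small. It would be interesting to know which regularity or monotonicity conditions on a kernel rule out such behavior.

## A Proofs of the Oscillation Lemma and the Size Stabilization Theorem

We use the following theorem of Hörmander [21]. Let $\psi\in C_c^\infty(\mathbb R^2)$, and let $S$ be real and smooth near $\operatorname{supp}\psi$, with $\partial_x\partial_yS\ne0$ there. Then the integral operator with kernel $\psi e^{i\nu S}$ has norm $O(|\nu|^{-1/2})$ on $L^2(\mathbb R)$.

*Proof of Lemma 4.1.* A dilation multiplies $(x+y)^{i\nu}H$ by a unimodular constant, so we may take $s=1$. Each test function then has $L^1$ norm at most $A\sqrt\kappa+\kappa$ outside $[\kappa,1/\kappa]$.

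In each variable, insert a smooth cutoff with values in $[0,1]$ that equals $1$ on this interval and has compact support in $(0,\infty)$. This changes the integral by at most $2\sup|H|\,(A\sqrt\kappa+\kappa)$. Since $\partial_x\partial_y\log(x+y)=-(x+y)^{-2}$, the remaining integral is at most $C_{\kappa,H}A^2|\nu|^{-1/2}$. Let $|\nu|\to\infty$ and then $\kappa\to0$. ∎

*Proof of Theorem 4.2.* As in the theory of the constant kernel [13], we use the Riccati equation for the Fourier transform.

We may assume $\eta_0\le1/100$. By Lévy's continuity theorem and the continuity of $1-e^{-a}$, there is $\eta_1>0$ with this property: a probability measure whose transform is uniformly within $\eta_1$ of $(1+i\xi)^{-1}$ has distribution function uniformly within $\eta_0$ of the exponential one. Set
$$W=(100R)^4,\qquad \Xi=\max(20W\Lambda^2,\ 3/\eta_1),\qquad A=8W\Lambda^2\sqrt\Xi,\qquad \delta=(9\Lambda\Xi^2)^{-2}.$$
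The function $U(\tau)=s^{1/2}\|g_\tau\|_2$ is continuous, and $U(0)<A$. We assume that $U\le A$ on $[0,T]$ and show that $U\le3A/4$ there. All the estimates below then hold for all time.

*Step 1: the transform.* On $[0,T]$ we have $|E-1|\le\delta$. Use (2.2) with $\phi=e^{-i\xi x}$, together with $\iint(K/E-1)\,gg=0$. This gives
$$\hat g'=-\hat g+\hat g^2+\mathcal E,\qquad \mathcal E=\iint\Big(\frac KE-1\Big)(e^{-i\xi x}-1)(e^{-i\xi y}-1)\,gg .$$
Fix $\xi\ne0$ and let $Y=|\xi|s$, so that $Y'=Y$. Since $[K/E-1]_A\le4\delta$ and $|K/E-1|\le\Lambda^2$,
$$|\mathcal E|\le\min(16\delta,\ \Lambda^2Y^2).$$

The function $\hat g_*=(1+i\xi s)^{-1}$ solves the same equation with $\mathcal E=0$. Thus $\Delta=\hat g-\hat g_*$ satisfies
$$\Delta'=(-1+\hat g+\hat g_*)\Delta+\mathcal E.$$
The coefficient has real part at most $1$, so $(|\Delta|/Y)'\le|\mathcal E|/Y$. Integrating,
$$\frac{|\Delta|}Y\le\delta+\int_0^\infty\min\Big(\frac{16\delta}{y^2},\Lambda^2\Big)dy=\delta+8\Lambda\sqrt\delta\le\Xi^{-2}.$$
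Hence $|\Delta|\le1/\Xi$ while $Y\le\Xi$.

At the first time when $Y\ge\Xi$, we have $|\hat g|\le2/\Xi$. If that time is $0$, this follows from hypothesis 2. Moreover,
$$|\hat g|'\le-|\hat g|+|\hat g|^2+16\delta,$$
and the right-hand side is negative when $|\hat g|=2/\Xi$. Therefore
$$|\hat g(\xi)|\le2/\Xi\qquad\text{whenever }|\xi|s\ge\Xi.\tag{A.1}$$
It follows that $|\Delta|\le3/\Xi\le\eta_1$ at every frequency. This proves the claim about the distribution function on $[0,T]$.

*Step 2: the loss rate.* In strong form, (2.2) reads
$$g'=(1-\ell)g+q,\qquad \ell(x)=\frac2E\int K(x,y)g(y)\,dy,\qquad 0\le q\le\Lambda^2\,g*g .$$
Suppose that $x\le s/(100R)$ or $x\ge100Rs$. By Step 1 and Markov's inequality, the set of $y$ with $x/y\notin[1/R,R]$ has $g$-measure at least $0.98$. Hence
$$\ell(x)\ge1.96\,\frac{1-\delta}{1+\delta}\ge1.9.$$
A fixed $x$ lies in the remaining range for a time at most $2\log(100R)$, and $\ell\ge0$ there. Consequently, for all $x$ and $0\le\sigma\le\tau\le T$,
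$$\exp\int_\sigma^\tau(1-\ell)\le We^{-0.9(\tau-\sigma)}.\tag{A.2}$$

*Step 3: the $L^2$ bound.* Plancherel's theorem and (A.1) give
$$s^{1/2}\|g*g\|_2\le\sqrt\Xi+2A/\Xi.$$
By Duhamel's formula and (A.2),
$$U(\tau)\le W\Lambda+W\Lambda^2\Big(\sqrt\Xi+\frac{2A}\Xi\Big)\int_0^\tau e^{-0.4(\tau-\sigma)}d\sigma\le\frac A8+\frac{5A}{16}+\frac A4<\frac{3A}4.\qquad∎$$

## B Proof of the Reduction Lemma

Here constants may depend on $P$, but not on $R$, $\rho$, $\omega$, or $\gamma$. The symbol $o(1)$ denotes a quantity that tends to zero as $\omega\to\infty$, with the earlier parameters fixed, uniformly in $z$ and $\tau$.

Choose $\Lambda\ge2\cdot3^d$, depending only on $P$, so that $\Lambda^{-1}\le K\le\Lambda$ for all small $\rho$ and $\gamma$. Given $R$, take $A$ and $\delta$ from Theorem 4.2 with $\eta_0=R^{-1/4}$. The theorem remains true if $\delta$ is decreased, so we assume $\delta\le R^{-1/4}$.

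*The kernel.* By (5.3),
$$K=1+\chi\sum_{a+b\ne0}P_{ab}\,(x+y)^{i\nu_{a+b}}x^{-i\nu_a}y^{-i\nu_b}-\rho\chi O_1+(K-K_*).\tag{B.1}$$
The sum is finite, and $|\nu_k|\to\infty$ for each $k\ne0$. Lemma 4.1 therefore gives
$$[K-1]_A\le o(1)+18\rho+\gamma.$$
At extreme ratios, $|K-1|\le\gamma$. Thus hypothesis 1 of Theorem 4.2 holds when $\rho$ and $\gamma$ are small and $\omega$ is large.

*The data.* Expanding the Poisson kernels,
$$f^z(x)=e^{-x}\sum_{k\in\mathbb Z^d}\Big(\prod_jr_j^{|k_j|}\Big)x^{i\nu_k},\qquad r_j<\tfrac12 .$$
For $|\nu|\ge1$, put $\vartheta=\pi/2-|\arctan\xi|$. Stirling's formula gives
$$\Big|\int_0^\infty x^{i\nu}e^{-(1+i\xi)x}dx\Big|=\big|\Gamma(1+i\nu)(1+i\xi)^{-1-i\nu}\big|\le C|\nu|^{1/2}e^{-|\nu|\vartheta}\sin\vartheta\le C|\nu|^{-1/2}.$$
Also $\Gamma(2+i\nu)\to0$ as $|\nu|\to\infty$. By dominated convergence in $k$, the datum $f^z$ satisfies
$$N(0)=1+o(1),\qquad s_0=1+o(1),\qquad \sup_\xi|\hat g_0(\xi)-(1+i\xi s_0)^{-1}|=o(1),$$
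and $c_k(0)=r^k+o(1)$ for each $k\in\mathbb N^d$.

The two transforms being compared belong to probability densities with equal means and uniformly bounded second moments. Their difference is therefore also $O(\xi^2)$, and hence is at most $o(1)\min(1,|\xi|s_0)$. Together with $f^z\le3^de^{-x}$, this gives hypothesis 2 and conclusion (a) for large $\omega$, with room to spare.

For probability densities $g$ and $\bar g$,
$$|\hat g(\xi)-\hat{\bar g}(\xi)|\le\min(1,|\xi|)\int(1+x)|g-\bar g|.$$
Apply this both to the data and to the exponential densities with their means. It shows that hypothesis 2 persists within distance $\gamma$ of $f^z$ when $\gamma$ is small, and the same is clear for (a).

Theorem 4.2 now applies, and it gives (d). With Markov's inequality, it also shows that $g$ has measure at most $3R^{-1/4}$ outside $[R^{-1/4}s,R^{1/4}s]$. Therefore, at all times,
$$\iint(1-\chi)\,gg\le6R^{-1/4}.\tag{B.2}$$

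*The modes.* Let $0<|k|_1\le n$. By (2.2),
$$c_k'=c_k+\frac1E\iint K\,(x+y)^{-i\nu_k}\,gg-\frac2E\iint K\,x^{-i\nu_k}\,gg .$$
Since $[K-1]_A\le\delta$, we have $E=1+O(\delta)$, and the last integral is $c_k+O(\delta)$.

Insert (B.1) into the other integral. By Lemma 4.1, the constant term and the terms with $a+b\ne k$ contribute $o(1)$. By (B.2), each term with $a+b=k$ contributes $P_{ab}c_ac_b+O(R^{-1/4})$. Thus
$$c_k'=-c_k+\sum_{a+b=k}P_{ab}c_ac_b+O(R^{-1/4}+\rho+\gamma)+o(1).$$
Integrating (B.1) itself against $gg$ gives, in the same way,
$$E=1-\rho Z_1+O(\rho R^{-1/4}+\gamma)+o(1).$$
Now choose $R$ large, then $\rho$ small, then $\omega$ large, and finally $\gamma$ small. This proves (b) and (c). ∎

## C Proof of the Restoration Lemma

Here constants depend only on $d$ and the $G_j$. We work on $[0,\tau^*)$, where $|c_{e_j}|\le\sqrt3/4<0.44$. The second sum in the definition of $P$ contributes to $P_{ab}$ only when $a+b=\pm e_j$ for some $j$.

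*Step 1: the high harmonic is negligible.* For $m=1,2,4,\dots,n/2$, equation (5.1) and condition (b) give
$$|c_{2me_j}'+c_{2me_j}-\Phi_{2m}c_{me_j}^2|\le\eta .$$
Define $b_1=0.44$ and $b_{2m}=b_m^2+\eta$. By (a) and induction, $|c_{me_j}|\le b_m$ throughout $[0,\tau^*)$ for $m=1,2,4,\dots,n$.

As $\eta\to0$, we have $b_n\to0.44^n$. We may therefore fix $\eta\le2^{-n}$ so that $|c_{ne_j}|\le2^{-n}$.

For $k=e_j$, the linear terms coming from $\Psi$ cancel $-c_{e_j}$ exactly, and (b) becomes
$$c_{e_j}'=-\frac4M\,c_{(n+1)e_j}\overline{c_{ne_j}}+\mu\sum_kG_{jk}\,c_{k+e_j}\overline{c_k}+O(\eta).$$
Hence
$$c_{e_j}'=\mu\sum_kG_{jk}\,c_{k+e_j}\overline{c_k}+O(2^{-n}).\tag{C.1}$$
In particular, $c_{e_j}'=O(\mu)=O(n^{-2})$.

*Step 2: the low modes factor.* For $k\in\mathbb N^d$, put $\mathbf c^k=\prod_jc_{e_j}^{k_j}$. We claim that
$$c_k=\mathbf c^k+O(n^{-2})\qquad(|k|_1\le D+1).\tag{C.2}$$
The exact relation $c_k=\mathbf c^k$ is that of Poisson kernels, familiar from the Ott–Antonsen reduction for coupled oscillators [16].

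The claim is trivial for $|k|_1\le1$, and we proceed by induction on $|k|_1$. Let $|k|_1\ge2$, and let $\mathcal H$ be the set of $a\in\mathbb N^d$ with $a_j\in\{\lfloor k_j/2\rfloor,\lceil k_j/2\rceil\}$ for every $j$. For $0\le m\le D+1$ we have $\Phi_m=1+O(n^{-2})$. Thus (5.1) and (b) give
$$c_k'=-c_k+\frac1{|\mathcal H|}\sum_{a\in\mathcal H}c_ac_{k-a}+O(n^{-2}).$$

Let $\pi_k$ be the fraction of $a\in\mathcal H$ that equal $0$ or $k$. It is $2^{1-|k|_1}$ if $k\in\{0,1\}^d$ and zero otherwise, so $\pi_k\le1/2$. For every other $a\in\mathcal H$, the induction hypothesis gives $c_ac_{k-a}=\mathbf c^k+O(n^{-2})$. By Step 1, $(\mathbf c^k)'=O(n^{-2})$. Therefore
$$(c_k-\mathbf c^k)'=-(1-\pi_k)(c_k-\mathbf c^k)+O(n^{-2}).$$
The initial difference is $O(\eta)$ by (a). This proves (C.2), uniformly in time.

*Step 3: the program.* By (C.2), $c_{k+e_j}\overline{c_k}=c_{e_j}I^k+O(n^{-2})$ for $|k|_1\le D$. For large $n$ we have $2^{-n}\le\mu n^{-2}$, so (C.1) becomes
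$$c_{e_j}'=\mu\,c_{e_j}G_j(I)+O(\mu n^{-2}).$$
Finally,
$$Z_j'=32\operatorname{Re}\big(\overline{c_{e_j}}\,c_{e_j}'\big)=32\mu I_jG_j(I)+O(\mu n^{-2}).\qquad∎$$
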